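\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bd}{\partial X}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\mathsf d}
\newcommand{\Prob}{\mathbb P}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\PML}{\mathbb P\mathcal{ML}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Out}{Out}
\newcommand{\Restate}[4]{\medskip\par\noindent{\bf #1 \ref{#2} #3} {\it #4}\par\medskip}

\begin{document}

\title[Boundary representations]{Boundary representations of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random walk on a group determines a unitary representation on the $L^2$--space of its Poisson boundary, and Bader and Muchnik conjectured that this representation is irreducible. The conjecture fails for some solvable groups. We prove it for every countable acylindrically hyperbolic group and every generating measure of finite entropy, with no symmetry or moment assumption. This covers hyperbolic and relatively hyperbolic groups, mapping class groups, $\Out(F_n)$, and the hierarchically hyperbolic groups whose top-level space is unbounded, apart from elementary cases. We also compute all intertwiners from such a representation to the representation of an arbitrary quasi-invariant measure on the boundary. It follows that the representation determines the class of the harmonic measure. The main tool is a packing lemma for cones at infinity, which forces each intertwiner to have a kernel away from the diagonal.
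\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The boundary of a hierarchically hyperbolic group was constructed by Durham, Hagen and Sisto \cite{DHS}. Their main structural results come from one principle. Unless the group has an evident finite orbit, a stationary measure on the boundary is carried by the Gromov boundary of a single hyperbolic space, and there acylindricity and north--south dynamics are available. In particular, they identify this boundary with the Poisson boundary.

In this paper we study operators on the boundary, where similar dynamics appears. We solve a problem in representation theory, and the solution works for any acylindrical action.

\subsection*{Introduction to boundary representations}
Let a countable group $G$ act on a probability space $(B,\lambda)$, preserving the class of $\lambda$. The \emph{quasi-regular representation} on $L^2(B,\lambda)$ is
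\[
\pi_\lambda(g)\varphi(\xi)=\Big(\frac{d\,g\lambda}{d\lambda}(\xi)\Big)^{1/2}\varphi(g^{-1}\xi).
\]
If $\pi_\lambda$ is irreducible then the action is ergodic, but irreducibility is much stronger. Bader and Muchnik \cite{BM} conjectured that it holds when $(B,\lambda)$ is the Poisson boundary of a random walk. Bj\"orklund, Hartman and Oppelmayer \cite{BHO} found a counterexample on a solvable Baumslag--Solitar group, so some hypothesis on $G$ is needed.

The evidence for the conjecture comes from nonpositive curvature. Irreducibility is known for lattices in semisimple groups acting on flag manifolds \cite{CS}, and for several families of measures on the boundary of a free group \cite{FTP,FTS,KS}. For Patterson--Sullivan measures it was proved by Bader--Muchnik for compact negatively curved manifolds, by Boyer \cite{Boy} for convex cocompact groups of CAT$(-1)$ spaces, and by Garncarek \cite{Gar} for hyperbolic groups. By \cite{BHM2}, Garncarek's theorem includes symmetric finitely supported walks on hyperbolic groups. Ma \cite{Ma} proved irreducibility for the mapping class group with the Thurston measure on $\PML$.

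These arguments use fine regularity of the measure, such as conformality and two-sided estimates for shadows. Harmonic measures need not be this regular. For instance, a finitely supported walk on the mapping class group has harmonic measure singular to the Thurston measure \cite{Gad}. To our knowledge, the conjecture was open for these walks, for finitely supported walks on $\Out(F_n)$, and for general walks of finite entropy on free groups.

\subsection*{Irreducibility}
A probability measure on $G$ is \emph{generating} if its support generates $G$ as a semigroup.

\Restate{Theorem}{thm:BM}{(The Bader--Muchnik conjecture)}{Let $G$ be a countable acylindrically hyperbolic group and let $\mu$ be a generating probability measure of finite entropy. Then the quasi-regular representation of $G$ on the Poisson boundary of $(G,\mu)$ is irreducible.}

Every measure with finite first moment in a word metric from a finite generating set has finite entropy. Finite entropy is also the hypothesis under which the Poisson boundary is known to be a Gromov boundary \cite{CFFT}. That identification can fail in general, even for free groups \cite{CF}.

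We deduce the theorem from a statement about Gromov boundaries.

\Restate{Theorem}{thm:main}{(Intertwiners)}{Let a countable group $G$ act acylindrically and nonelementarily on a separable geodesic hyperbolic space $X$. Let $\mu$ be a generating probability measure which has finite entropy or finite first moment in $X$, and let $\nu$ be its harmonic measure on $\bd$. Let $\lambda$ be any quasi-invariant finite Borel measure on $\bd$. If $\nu\ll\lambda$, then every intertwiner $\pi_\nu\to\pi_\lambda$ is a scalar multiple of $\varphi\mapsto(d\nu/d\lambda)^{1/2}\varphi$. Otherwise every intertwiner is zero. In particular, $\pi_\nu$ is irreducible.}

Thus two such walks give equivalent representations exactly when their harmonic measures are equivalent (Corollary~\ref{cor:rigidity}). For Patterson--Sullivan measures, this kind of rigidity is due to \cite{BM,Gar}.

\subsection*{Packings and kernels}
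The method of \cite{BM,Gar} approximates rank-one operators by averages of $\pi_\nu(g)$ over spheres. We start instead from an intertwiner $T$ and study it far from the diagonal.

We construct finite sets $A\subset G$ and open sets $C,D\subset\bd$ such that the sets $gC$, for $g\in A$, are small and disjoint, and so are the sets $g^{-1}D$. The sets $gC$ fill a definite part of the harmonic measure. Moving the elements of $A$ across $T$, and using the disjointness of the sets $g^{-1}D$, shows that a corner of $T$ is Hilbert--Schmidt. The contracting dynamics then spreads this corner over all pairs of distinct points, so $T$ has an equivariant kernel there. Ergodicity and a Perron--Frobenius argument show that the kernel vanishes.

Hilbert--Schmidt conditions on such corners appear as a hypothesis in the work of Hebisch, Kuhn and Steger on free groups \cite{HKS}. Our packing lemma adapts the count of branch points by Burton and Keane \cite{BK}. It is a relative of the ``magic lemma'' of Benjamini and Schramm \cite{BS} and its hyperbolic versions \cite{Hut,ChS}. The use of entropy to control the Green metric comes from \cite{BHM1}.

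\subsubsection*{What is needed from earlier work}
Theorem~\ref{thm:main} uses the convergence theorem of Maher and Tiozzo \cite{MT} and basic hyperbolic geometry. To pass to Theorem~\ref{thm:BM} we also use \cite{Osi} and \cite{CFFT}.

\subsection*{Applications and questions}
Theorem~\ref{thm:BM} applies to $\Out(F_n)$ for $n\geq2$, which is acylindrically hyperbolic \cite{BF,Osi}. In Section~\ref{sec:HHG} we treat hierarchically hyperbolic groups, and obtain in particular:

\Restate{Corollary}{cor:MCG}{(Mapping class groups)}{Let $S$ be an orientable surface of genus $g$ with $p$ punctures, where $3g-3+p\geq2$. Let $\mu$ be a generating measure on $\MCG(S)$ which has finite entropy or finite first moment in the curve graph, and let $\nu$ be its stationary measure on $\PML(S)$. Then $L^2(\PML(S),\nu)$ is irreducible. If $\mu$ is finitely supported, then this representation is not equivalent to the one defined by the Thurston measure.}

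Two cases are not covered by our argument.

\begin{question}
Is $\pi_\nu$ irreducible when $\mu$ has both infinite entropy and infinite first moment?
\end{question}

\begin{question}
Does the Bader--Muchnik conjecture hold for finitely supported walks on groups acting geometrically on products of trees?
\end{question}

\subsection*{Outline of this paper}
Section~\ref{sec:background} collects background. In Section~\ref{sec:packing} we prove the packing lemma, and in Section~\ref{sec:green} we apply it to level sets of the Green function. Section~\ref{sec:kernels} constructs the kernel of an intertwiner, and Section~\ref{sec:irreducible} proves the main theorems. Section~\ref{sec:HHG} concerns hierarchically hyperbolic groups.

\section{Background}\label{sec:background}

\subsection{Hyperbolic spaces and acylindrical actions}
Until Section~\ref{sec:HHG}, $G$ is a countable group acting by isometries on a separable geodesic hyperbolic space $(X,\dist)$, which need not be proper. Fix $o\in X$, and write $|x|=\dist(o,x)$ and $|g|=|go|$. The Gromov product based at $w$ is $(x|y)_w$, and we omit $w$ when $w=o$. We extend it to $X\cup\bd$ by taking the infimum, over approximating sequences, of the lower limit.

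Fix $\delta\geq1$ so that triangles are \emph{$\delta$--thin}: on geodesics $[w,x]$ and $[w,y]$, the two points at distance $t\leq(x|y)_w$ from $w$ are within $\delta$ of each other. Then
\begin{equation}\label{eq:hyp}
(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta\qquad\text{for }x,y,z\in X\cup\bd .
\end{equation}
For points of $X$ we also have the identity
\begin{equation}\label{eq:base}
(x|y)_v=(x|y)_w+\dist(v,w)-(x|v)_w-(y|v)_w .
\end{equation}
It holds for $x,y\in\bd$ up to an error bounded in terms of $\delta$.

Fix a visual metric $\rho$ on $\bd$, so that $\frac12e^{-\epsilon(\xi|\eta)}\leq\rho(\xi,\eta)\leq e^{-\epsilon(\xi|\eta)}$ for some $\epsilon>0$. The space $(\bd,\rho)$ is bounded and separable. Balls, diameters and Lipschitz functions on $\bd$ refer to $\rho$.

\begin{defn}[Acylindrical, nonelementary]
The action is \emph{acylindrical} if for each $r$ there are $\Lambda,N$ such that, whenever $\dist(p,q)\geq\Lambda$, at most $N$ elements of $G$ move both $p$ and $q$ by at most $r$. It is \emph{nonelementary} if there are two loxodromic elements with disjoint fixed sets in $\bd$. A group with such an action is \emph{acylindrically hyperbolic}.
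\end{defn}

We assume from now on that the action has both properties.

\subsection{Random walks}
Let $\mu$ be a generating probability measure on $G$, and let $\check\mu(g)=\mu(g^{-1})$. The \emph{entropy} of $\mu$ is $H(\mu)=-\sum\mu(g)\log\mu(g)$, and its \emph{first moment} is $\sum\mu(g)|g|$.

Let $(g_n)_{n\in\mathbb Z}$ be independent with law $\mu$. Define $w_n$ by $w_0=1$ and $w_n=w_{n-1}g_n$. Then $(w_n)_{n\geq0}$ and $(w_{-n})_{n\geq0}$ are independent walks driven by $\mu$ and $\check\mu$.

\begin{thm}[{\cite[Theorem 1.1]{MT}}]\label{thm:MT}
Almost surely, $w_no$ converges to a point $\xi_+\in\bd$ as $n\to\infty$. The law $\nu$ of $\xi_+$ has no atoms, and it is the unique $\mu$--stationary probability measure on $\bd$.
\end{thm}

We call $\nu$ the \emph{harmonic measure}. Likewise $w_{-n}o$ converges to a point $\xi_-$, whose law is the harmonic measure $\check\nu$ of $\check\mu$.

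\begin{thm}[\cite{CFFT}]\label{thm:CFFT}
If $H(\mu)<\infty$, then $(\bd,\nu)$ is the Poisson boundary of $(G,\mu)$.
\end{thm}

Let $F(g)>0$ be the probability that $w_n=g$ for some $n\geq0$, and write $F(A)=\sum_{g\in A}F(g)$. The walk is transient by Theorem~\ref{thm:MT}. So the Green function $\Gamma(g)=\sum_{n\geq0}\mu^{*n}(g)$ is finite, and $\Gamma(g)=F(g)\Gamma(1)$. The following facts are standard.

\begin{lem}\label{lem:basic}
The following hold.
\begin{enumerate}
\item For all $g\in G$, we have $\nu\geq F(g)\,g\nu$ and $\check\nu\geq F(g)\,g^{-1}\check\nu$. In particular, $\nu$ and $\check\nu$ are quasi-invariant.\label{item:dom}
\item Each neighborhood of a fixed point of a loxodromic element has positive measure for $\nu$ and for $\check\nu$. No $G$--invariant probability measure is equivalent to $\nu$.\label{item:pos}
\item The action of $G$ on $(\bd\times\bd,\check\nu\times\nu)$ is ergodic. Hence so are the actions on $(\bd,\nu)$ and $(\bd,\check\nu)$.\label{item:erg}
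\end{enumerate}
\end{lem}

\begin{proof}
Given that the walk visits $g$, its limit has law $g\nu$ by the strong Markov property. The $\check\mu$--walk visits $g^{-1}$ with probability $F(g)$, because $\check\mu^{*n}(g^{-1})=\mu^{*n}(g)$. This gives \eqref{item:dom}.

Let $\gamma$ be loxodromic and let $U$ be a neighborhood of its attracting point. North--south dynamics gives $\gamma^nm(U)\to1$ for every probability measure $m$ without atoms. Together with quasi-invariance, this gives \eqref{item:pos}.

Shifting the sequence $(g_n)$ by $k$ places changes $(\xi_-,\xi_+)$ to $w_k^{-1}(\xi_-,\xi_+)$. The shift is ergodic, which gives \eqref{item:erg}.
\end{proof}

The next lemma is the form in which we use the contracting dynamics.

\begin{lem}[Spreading a rectangle]\label{lem:spread}
Let $D\subset\bd$ be open with $\check\nu(D)>0$, and let $E\subset\bd$ be Borel with $\nu(E)>0$. For $\nu$--almost every $\xi$ and every $s>0$, there is $g\in G$ such that $\xi\in gE$ and $gD$ contains the complement of the ball $B(\xi,s)$.
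\end{lem}

\begin{proof}
Choose a set $D_0$ with $\check\nu(D_0)>0$ whose $t$--neighborhood lies in $D$, for some $t>0$. By ergodicity of the shift, almost surely there are infinitely many $n>0$ with $w_n^{-1}\xi_-\in D_0$ and $w_n^{-1}\xi_+\in E$. Also $\xi_-\neq\xi_+$ almost surely.

Fix such a sample path and $s>0$. There is $b$ such that $(\eta|\xi_+)\leq b$ when $\eta=\xi_-$ or $\eta\notin B(\xi_+,s)$. Since $(w_no|\xi_+)\to\infty$, inequality \eqref{eq:hyp} gives $(\eta|w_no)\leq b+\delta$ for all these $\eta$, once $n$ is large. By \eqref{eq:base},
\[
(w_n^{-1}\eta\,|\,w_n^{-1}\xi_-)=(\eta|\xi_-)_{w_no}\longrightarrow\infty
\]
uniformly in $\eta\notin B(\xi_+,s)$. So we may take $g=w_n$ for a large $n$ as in the first paragraph.
\end{proof}

\subsection{Local intertwiners}
Throughout, $\lambda$ denotes a quasi-invariant finite Borel measure on $\bd$. An \emph{intertwiner} is a bounded operator $T:L^2(\nu)\to L^2(\lambda)$ with $T\pi_\nu(g)=\pi_\lambda(g)T$ for all $g\in G$. We write $\one_U$ both for an indicator function and for multiplication by it.

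\begin{defn}[Separated, local]
Borel sets $U,V\subset\bd$ are \emph{separated} if $\rho(U,V)>0$. The operator $T$ is \emph{local} if $\one_VT\one_U=0$ whenever $U,V$ are separated.
\end{defn}

\begin{rem}[Disjoint sets are almost separated]\label{rem:sep}
Let $U,V$ be disjoint Borel sets. Choose closed sets $U_n\subset U$ with $\nu(U-U_n)<2^{-n}$. Remove a small neighborhood of $U_n$ from $V$ to get $V_n$ with $\lambda(V-V_n)<2^{-n}$. Then $U_n,V_n$ are separated, and $\one_{U_n}\to\one_U$ and $\one_{V_n}\to\one_V$ almost everywhere for $\nu$ and $\lambda$ respectively.
\end{rem}

\begin{lem}\label{lem:local}
Let $T$ be a local intertwiner. If $\nu\ll\lambda$, then $T$ is a scalar multiple of $J:\varphi\mapsto(d\nu/d\lambda)^{1/2}\varphi$. Otherwise $T=0$.
\end{lem}

\begin{proof}
By Remark~\ref{rem:sep}, $\one_VT\one_U=0$ for all disjoint $U,V$. Hence $T\one_U=\one_UT$ for all Borel $U$. Taking $U$ to be $\nu$--null shows that $T$ has image in $L^2(\lambda_a)$, where $\lambda_a$ is the part of $\lambda$ that is absolutely continuous with respect to $\nu$.

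The measure $\lambda_a$ is quasi-invariant, so by ergodicity it is zero or equivalent to $\nu$. In the first case $T=0$. In the second case $\nu\ll\lambda$, and $J$ is a unitary intertwiner onto $L^2(\lambda_a)$. Then $J^*T$ commutes with $L^\infty(\nu)$, so it is multiplication by a bounded function. This function is $G$--invariant, hence constant.
\end{proof}

\section{Packing cones in the boundary}\label{sec:packing}

Consider a finite set of vertices in a trivalent tree. A definite proportion of them have a branch which contains no other vertex of the set, because a finite tree has more leaves than branch points. Here is the analogue for acylindrical actions.

\begin{prop}[Packing]\label{prop:packing}
There are $\kappa>0$ and open sets $C_1,C_2,C_3\subset\bd$, each containing a fixed point of a loxodromic element, with the following property. Let $A\subset G$ be finite, let $\omega:A\to(0,\infty)$ be a weight, and suppose that one of the following holds:
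\begin{enumerate}[(a)]
\item $\omega(g)\leq e\,\omega(h)$ for all $g,h\in A$;\label{item:flat}
\item $|g|\leq|h|+1$ for all $g,h\in A$.\label{item:annulus}
\end{enumerate}
Then there are $j$ and $A'\subset A$ with $\omega(A')\geq\kappa\,\omega(A)$ such that the sets $gC_j$, for $g\in A'$, are pairwise disjoint and satisfy $\diam(gC_j)\leq e^{-\epsilon|g|}$.
\end{prop}

\begin{proof}
Let $\Lambda\geq1$ and $N$ be the acylindricity constants for $r=4\delta+2$. Choose three distinct fixed points $\zeta_1,\zeta_2,\zeta_3$ of loxodromic elements, and put
\[
a=3\delta+\max_{i\neq j}(\zeta_i|\zeta_j),\qquad L=100(\Lambda+a+\delta).
\]
Choose $z\in X$ with $(z|\zeta_j)\geq L$, and let $x_j$ be the point of $[o,z]$ with $|x_j|=L$. Then $(x_j|\zeta_j)\geq L-\delta$, so \eqref{eq:hyp} gives $(x_i|x_j)\leq a-\delta$ for $i\neq j$. Fix geodesics $[o,x_j]$. Let $C_j$ be an open neighborhood of $\zeta_j$ on which $(\,\cdot\,|\zeta_j)\geq L$. Then $(\xi|x_j)\geq L-2\delta$ for $\xi\in C_j$.

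\textbf{Tips:} Let $g\in G$. By \eqref{eq:hyp}, at most one $j$ has $(g^{-1}o|x_j)>a$. Choose two indices $j$ with $(g^{-1}o|x_j)\leq a$, and call the corresponding points $y=gx_j$ the \emph{tips} of $g$. We regard a tip as remembering its \emph{owner} $g$ and its \emph{label} $j$. We have $(o|y)_{go}\leq a$, and therefore
\begin{equation}\label{eq:tip}
|g|+L-2a\leq|y|\leq|g|+L,\qquad (y|go)\geq|g|-a .
\end{equation}
The two tips $y,y'$ of $g$ satisfy $\dist(y,y')\geq2L-2a$, so
\begin{equation}\label{eq:twins}
|g|-a-\delta\leq(y|y')\leq|g|+a .
\end{equation}
If $y=gx_j$ is a tip, then
\begin{equation}\label{eq:cone}
(\xi|y)\geq|g|+L-2a-4\delta\qquad\text{for all }\xi\in gC_j .
\end{equation}
Indeed, let $z$ be a late term of a sequence converging to $\xi$. Then $(z|y)_{go}\geq L-3\delta$, so $(o|z)_{go}\leq a+\delta$ by \eqref{eq:hyp}. Now apply \eqref{eq:base} with $v=o$ and $w=go$.

By \eqref{eq:cone}, any two points of $gC_j$ have Gromov product at least $|g|$. Thus $\diam(gC_j)\leq e^{-\epsilon|g|}$ whenever $gx_j$ is a tip.

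\textbf{Removing overlaps:} Call distinct $g,h\in A$ \emph{adjacent} if they have tips $y,y'$ with $(y|y')>\max\{|g|,|h|\}+\Lambda$. We claim that each $g$ is adjacent to at most $\Delta=6N(L+1)^2$ elements.

Fix $g$, and fix a geodesic from $o$ to each of its tips. Let $h$ be adjacent to $g$ through $y$ and $y'=hx_j$, and put $m=\max\{|g|,|h|\}$. Then $0\leq m-|g|\leq L$. Let $\gamma$ be the chosen geodesic to $y$, and let $\gamma'$ be a geodesic from $o$ to $y'$.

For $t\in[m,m+\Lambda]$ we have $\dist(\gamma(t),\gamma'(t))\leq\delta$. Moreover $|y'|-t\leq|y'|-|h|\leq(o|ho)_{y'}$. So $\gamma'(t)$ is within $\delta$ of the point of $h[o,x_j]$ at distance $|y'|-t$ from $y'$. Hence there are $p,q\in[o,x_j]$, with $q$ at distance $\Lambda$ beyond $p$, such that
\[
\dist(hp,\gamma(m))\leq2\delta,\qquad\dist(hq,\gamma(m+\Lambda))\leq2\delta .
\]

Let the \emph{type} of $h$ consist of $y$, $j$, and the integer parts of $m-|g|$ and $|p|$. There are at most $6(L+1)^2$ types. If $h'$ has the same type as $h$, then $h^{-1}h'$ moves each of $p,q$ by at most $4\delta+2$. So each type occurs at most $N$ times, which proves the claim.

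We can therefore color $A$ with at most $\Delta+1$ colors so that adjacent elements have different colors. Let $A_1$ be a color class with $\omega(A_1)\geq\omega(A)/(\Delta+1)$. For tips $y,y'$ of distinct $g,h\in A_1$, we have
\begin{equation}\label{eq:sparse}
(y|y')\leq\max\{|g|,|h|\}+\Lambda .
\end{equation}
From now on we consider only tips of elements of $A_1$.

\textbf{Counting blocked tips:} A tip $y$ of $g$ is \emph{blocked} if some tip $z$, with owner different from $g$, satisfies $(y|z)\geq|g|+L/2$. By \eqref{eq:sparse}, the owner of $z$ then has length at least $|g|+L/2-\Lambda$. In particular, no tip is blocked in case \eqref{item:annulus}. We show that in general at most $|A_1|$ tips are blocked.

For each blocked tip $y$ of $g$, fix a tip $z=z(y)$ as above. Let $\mathcal H(y)$ be the set of $h\in A_1-\{g\}$ such that $|h|\geq|g|$ and $h$ has a tip $y'$ with $(y'|z)\geq|h|+L/4$. By \eqref{eq:tip}, $\mathcal H(y)$ contains the owner of $z$. Choose $h=h(y)\in\mathcal H(y)$ with $|h|$ minimal, and let $y'$ be the corresponding tip. By \eqref{eq:hyp} and \eqref{eq:sparse},
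\[
\min\{|g|+L/2,\ |h|+L/4\}-\delta\leq(y|y')\leq|h|+\Lambda .
\]
Since $L/4-\delta>\Lambda$, the minimum is attained by the first term. Thus
\begin{equation}\label{eq:next}
(y|y')\geq|g|+L/2-\delta,\qquad|h|\geq|g|+L/2-\Lambda-\delta .
\end{equation}

We claim that $y\mapsto h(y)$ is injective. Suppose that distinct blocked tips $y_1,y_2$ have $h(y_1)=h(y_2)=h$. Denote their owners by $g_1,g_2$, where $|g_1|\leq|g_2|$. Let $y_1',y_2'$ be the corresponding tips of $h$, and let $z_1=z(y_1)$. Apply \eqref{eq:hyp} along the chain $y_2,y_2',y_1',z_1$. By \eqref{eq:twins} and \eqref{eq:next},
\begin{align*}
(y_2|z_1)&\geq\min\{|g_2|+L/2-\delta,\ |h|-a-\delta,\ |h|+L/4\}-2\delta\\
&\geq|g_2|+L/2-\Lambda-a-4\delta\ \geq\ |g_2|+L/4 .
\end{align*}
If $g_1\neq g_2$, this says that $g_2\in\mathcal H(y_1)$. But $|g_2|<|h|$ by \eqref{eq:next}, which contradicts minimality. If $g_1=g_2$, then $(y_1|y_2)\geq|g_1|+L/4-\delta$, which contradicts \eqref{eq:twins}. This proves injectivity.

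\textbf{Conclusion:} There are $2|A_1|$ tips, so at least $|A_1|$ of them are unblocked. Give each tip the weight of its owner. In both cases \eqref{item:flat} and \eqref{item:annulus}, the unblocked tips have total weight at least $\omega(A_1)/e$. Choose a label $j$ carrying at least a third of this weight, and let $A'$ be the set of owners of unblocked tips with label $j$. Then $\omega(A')\geq\kappa\,\omega(A)$, where $\kappa=1/(3e(\Delta+1))$.

Suppose that $g,h\in A'$ are distinct, that $|g|\leq|h|$, and that $gC_j$ meets $hC_j$. By \eqref{eq:cone} and \eqref{eq:hyp},
\[
(gx_j|hx_j)\geq|g|+L-2a-5\delta\geq|g|+L/2 .
\]
Then $gx_j$ is blocked, a contradiction.
\end{proof}

\section{Packings and the Green function}\label{sec:green}

From now on, assume that $\mu$ has finite entropy or finite first moment. This assumption is used only in the next proposition.

\begin{prop}[Two-sided packings]\label{prop:twosided}
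There are $c>0$, open sets $C,D\subset\bd$ with $\nu(C)>0$ and $\check\nu(D)>0$, and finite sets $A_n\subset G$, such that:
\begin{enumerate}
\item the sets $gC$, for $g\in A_n$, are pairwise disjoint, and so are the sets $g^{-1}D$;
\item the diameters of all these sets are at most $e^{-\epsilon n}$;
\item $F(A_n)\geq c$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\mu$ has finite entropy, put $\ell(g)=-\log F(g)$. Otherwise put $\ell(g)=|g|$. In both cases $\ell\geq0$, and there is $h>0$ with $\mathbb E\,\ell(w_k)\leq hk$ for all $k$. In the first case this holds because $F\geq\mu^{*k}$ and $H(\mu^{*k})\leq kH(\mu)$. In the second it is the triangle inequality.

\textbf{A heavy level set:} Fix $n$. By Theorem~\ref{thm:MT}, there is $k_0$ such that $\Prob(|w_k|\geq n)\geq3/4$ for $k\geq k_0$. By Markov's inequality, $\Prob(\ell(w_k)\leq4hK)\geq3/4$ for $k\leq K$. Summing over $k_0\leq k\leq K$ gives
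\[
\sum_{|g|\geq n,\ \ell(g)\leq4hK}\Gamma(g)\ \geq\ \frac{K-k_0}{2}.
\]
The integer part of $\ell$ takes at most $4hK+1$ values in this sum. Taking $K$ large, we find a finite set $B_n$ on which the integer part of $\ell$ is constant, on which $|g|\geq n$, and with
\[
F(B_n)\geq\frac{1}{10\,h\,\Gamma(1)} .
\]
This lower bound does not depend on $n$.

\textbf{Packing on both sides:} The set $B_n$, with weight $F$, satisfies \eqref{item:flat} or \eqref{item:annulus} of Proposition~\ref{prop:packing}. That proposition gives a subset $B_n'$ and an index $i_n$. The set $(B_n')^{-1}$, with weight $g\mapsto F(g^{-1})$, satisfies the same condition. A second application gives a subset $A_n^{-1}$ and an index $j_n$. We have $F(A_n)\geq\kappa^2F(B_n)$.

Pass to a subsequence on which $(i_n,j_n)=(i,j)$ is constant, and renumber. Take $C=C_i$ and $D=C_j$. These sets have positive measure by Lemma~\ref{lem:basic}.\eqref{item:pos}.
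\end{proof}

\section{Intertwiners and their kernels}\label{sec:kernels}

Fix $C$, $D$ and $A_n$ as in Proposition~\ref{prop:twosided}.

\subsection{A Hilbert--Schmidt corner}

\begin{prop}\label{prop:corner}
There is a Borel set $E\subset\bd$ with $\nu(E)>0$ such that, for every intertwiner $T:L^2(\nu)\to L^2(\lambda)$, the operator $\one_DT\one_E$ is Hilbert--Schmidt. If $\lambda\perp\check\nu$, then $\one_DT\one_E=0$.
\end{prop}

\begin{proof}
\textbf{The set $E$:} Put
\[
r_n=\sum_{g\in A_n}F(g)^{1/2}\,\pi_\nu(g)\one_C .
\]
The summands have disjoint supports $gC$, and on $gC$ we have $r_n^2=F(g)\,d\,g\nu/d\nu$. By Lemma~\ref{lem:basic}.\eqref{item:dom},
\begin{equation}\label{eq:rn}
0\leq r_n\leq1,\qquad\int_{gC}r_n^2\,d\nu=F(g)\,\nu(C).
\end{equation}
In particular $\int r_n\,d\nu\geq\int r_n^2\,d\nu\geq c\,\nu(C)$. After passing to a subsequence, $r_n$ converges weakly in $L^2(\nu)$ to a function $r$ with $0\leq r\leq1$ and $r\neq0$. Choose $t>0$ such that $E=\{r\geq t\}$ has positive measure.

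\textbf{Moving the packing across $T$:} Fix $\xi_0\in C$ and put $u=T\one_C$. Let $f$ be a Lipschitz function on $\bd$. The diameters of the sets $gC$ tend to zero uniformly, so
\[
\Big\|\,fr_n-\sum_{g\in A_n}F(g)^{1/2}f(g\xi_0)\,\pi_\nu(g)\one_C\Big\|_\infty\longrightarrow0 .
\]
Also $fr_n\to fr$ weakly. Since $T$ is an intertwiner, for each $\psi\in L^2(D,\lambda)$ we obtain
\begin{equation}\label{eq:key}
\langle T(fr),\psi\rangle=\lim_n\sum_{g\in A_n}F(g)^{1/2}f(g\xi_0)\,\langle\pi_\lambda(g)u,\psi\rangle .
\end{equation}
Let $m$ be the finite measure $|u|^2\lambda$. Then $\|\one_D\pi_\lambda(g)u\|^2=m(g^{-1}D)$. The sets $g^{-1}D$ are disjoint, so
\begin{equation}\label{eq:bessel}
\sum_{g\in A_n}\|\one_D\pi_\lambda(g)u\|^2\leq\|u\|^2\leq\|T\|^2\,\nu(C).
\end{equation}

\textbf{The Hilbert--Schmidt bound:} Take finitely many Lipschitz functions $f_i$ and vectors $\psi_i\in L^2(D,\lambda)$. Put
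\[
\Phi(\xi,\eta)=\sum_if_i(\xi)\overline{\psi_i(\eta)},\qquad q(\xi)=\int_D|\Phi(\xi,\eta)|^2\,d\lambda(\eta).
\]
By \eqref{eq:key}, the Cauchy--Schwarz inequality and \eqref{eq:bessel},
\[
\Big|\sum_i\langle T(f_ir),\psi_i\rangle\Big|^2\leq\|T\|^2\limsup_n\sum_{g\in A_n}\nu(C)F(g)\,q(g\xi_0).
\]
The function $q$ is Lipschitz and nonnegative. By \eqref{eq:rn}, the last sum equals
\[
\sum_{g\in A_n}\int_{gC}q(g\xi_0)\,r_n^2\,d\nu\ \leq\ \int q\,d\nu+o(1).
\]
Therefore
\[
\Big|\sum_i\langle T(f_ir),\psi_i\rangle\Big|\leq\|T\|\,\|\Phi\|_{L^2(\nu\times\lambda)} .
\]
Lipschitz functions are dense in $L^2(\nu)$, so the Riesz representation theorem shows that $f\mapsto\one_DT(rf)$ has a square-integrable kernel. Precomposing with multiplication by the bounded function $\one_E/r$ shows that $\one_DT\one_E$ is Hilbert--Schmidt.

\textbf{The singular case:} Suppose that $\lambda\perp\check\nu$, so that $m\perp\check\nu$. Lemma~\ref{lem:basic}.\eqref{item:dom} gives $F(g)\check\nu(D)\leq\check\nu(g^{-1}D)$. So \eqref{eq:key} yields
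\[
|\langle T(fr),\psi\rangle|\leq\frac{\|f\|_\infty\|\psi\|}{\check\nu(D)^{1/2}}\,\limsup_n\sum_{g\in A_n}\check\nu(g^{-1}D)^{1/2}\,m(g^{-1}D)^{1/2}.
\]
Let $\theta>0$. There are a closed set $Y$ and a number $s>0$ such that $\check\nu(\bd-Y)<\theta$ and the $s$--neighborhood $Y'$ of $Y$ has $m(Y')<\theta$. For large $n$, each set $g^{-1}D$ either misses $Y$ or lies in $Y'$. These sets are disjoint, so applying Cauchy--Schwarz to each of the two families bounds the sum by $\theta^{1/2}(\|u\|+1)$.

Since $\theta$ was arbitrary, $\one_DT(rf)=0$ for all Lipschitz $f$, and hence for all $f\in L^2(\nu)$. Thus $\one_DT\one_E=0$.
\end{proof}

\subsection{The kernel away from the diagonal}
For a measurable function $k$ on $\bd\times\bd$, say that $k$ is \emph{equivariant} if, for each $g\in G$,
\begin{equation}\label{eq:equiv}
k(\eta,\xi)=\Big(\frac{d\,g\lambda}{d\lambda}(\eta)\Big)^{1/2}\Big(\frac{d\,g\nu}{d\nu}(\xi)\Big)^{1/2}k(g^{-1}\eta,g^{-1}\xi)
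\end{equation}
holds $\lambda\times\nu$--almost everywhere. The right side of \eqref{eq:equiv} is the kernel of $\pi_\lambda(g)K\pi_\nu(g)^{-1}$ when $K$ has kernel $k$. So a bounded operator with a nonnegative kernel is an intertwiner exactly when its kernel is equivariant.

\begin{prop}\label{prop:kernel}
Let $T:L^2(\nu)\to L^2(\lambda)$ be an intertwiner.
\begin{enumerate}
\item If $\lambda\perp\check\nu$, then $T$ is local.\label{item:sing}
\item If $\lambda$ is equivalent to $\check\nu$ and $T$ is not local, then there is an intertwiner $K:L^2(\nu)\to L^2(\lambda)$ given by an almost everywhere positive kernel.\label{item:equiv}
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Assembling the kernel:} For each $g\in G$, the operator
\[
\one_{gD}T\one_{gE}=\pi_\lambda(g)(\one_DT\one_E)\pi_\nu(g)^{-1}
\]
is Hilbert--Schmidt, by Proposition~\ref{prop:corner}. Two of these kernels agree almost everywhere on the intersection of their rectangles, since there they represent the same corner of $T$.

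By Lemma~\ref{lem:spread}, the rectangles $gD\times gE$ cover $(\bd-\{\xi\})\times\{\xi\}$ for almost every $\xi$. The diagonal is null because $\nu$ has no atoms. So the kernels combine to a function $k$ defined $\lambda\times\nu$--almost everywhere, and $k$ is equivariant.

Let $U,V$ be separated. By Lemma~\ref{lem:spread}, $U$ is, up to a null set, a countable disjoint union of sets $U_i$ such that each $V\times U_i$ lies in one of the rectangles. Hence, for $\varphi\in L^2(\nu)$ and $\psi\in L^2(\lambda)$,
\begin{equation}\label{eq:pieces}
\langle T\one_U\varphi,\one_V\psi\rangle=\sum_i\iint_{V\times U_i}k(\eta,\xi)\,\varphi(\xi)\overline{\psi(\eta)}\,d\lambda(\eta)\,d\nu(\xi).
\end{equation}
In particular, $T$ is local if $k=0$. When $\lambda\perp\check\nu$, Proposition~\ref{prop:corner} gives $k=0$. This proves \eqref{item:sing}.

\textbf{The phase is constant:} Assume the hypotheses of \eqref{item:equiv}, so that $k\neq0$. The function $k/|k|$, taken to be zero where $k=0$, is $G$--invariant by \eqref{eq:equiv}. By Lemma~\ref{lem:basic}.\eqref{item:erg} it is constant. After multiplying $T$ by a scalar, we may assume that $k>0$ almost everywhere.

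\textbf{The kernel is bounded as an operator:} Let $\varphi,\psi\geq0$. By \eqref{eq:pieces},
\begin{equation}\label{eq:rect}
\iint_{V\times U}k(\eta,\xi)\,\varphi(\xi)\psi(\eta)\,d\lambda\,d\nu\leq\|T\|\,\|\varphi\|\,\|\psi\|
\end{equation}
when $U,V$ are separated. By Remark~\ref{rem:sep} and Fatou's lemma, \eqref{eq:rect} holds for all disjoint Borel sets $U,V$.

Let $\mathcal P$ be a finite Borel partition of $\bd$. Assign each piece of $\mathcal P$ to $U$ or to $V$, independently and with equal probability. Averaging \eqref{eq:rect} shows that the integral of $k\varphi\psi$, over pairs of points in different pieces, is at most $4\|T\|\|\varphi\|\|\psi\|$. Now let $\mathcal P$ run through a refining sequence of partitions which separates points. By monotone convergence, the same bound holds for the integral over $\bd\times\bd$.

So $k$ is the kernel of a bounded operator $K$. It is an intertwiner because $k$ is equivariant.
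\end{proof}

\section{Irreducibility and rigidity}\label{sec:irreducible}

\subsection{Ruling out positive kernels}

\begin{lem}\label{lem:nopositive}
No intertwiner $K:L^2(\nu)\to L^2(\lambda)$, with $\lambda\neq0$, is given by an almost everywhere positive kernel.
\end{lem}

\begin{proof}
Suppose that $K$ exists, and let $P=K^*K$. Then $P$ and $P^2$ commute with $\pi_\nu$. By Tonelli's theorem, they are given by kernels which are almost everywhere positive and finite. These kernels are equivariant.

Since $\nu$ has no atoms, there are separated sets of positive measure, so $P$ is not local. By Proposition~\ref{prop:kernel}.\eqref{item:sing} with $\lambda=\nu$, the measures $\nu$ and $\check\nu$ are not mutually singular. Both are ergodic, so they are equivalent. Hence $G$ is ergodic on $(\bd\times\bd,\nu\times\nu)$.

The ratio of the kernels of $P^2$ and $P$ is $G$--invariant, and therefore equals a constant $b>0$. Thus $Q=P/b$ is a nonzero orthogonal projection with positive kernel. Let $\varphi\neq0$ be a real function in its image. Then
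\[
\|\varphi\|^2=\langle Q\varphi,\varphi\rangle\leq\langle Q|\varphi|,|\varphi|\rangle\leq\|\varphi\|^2 .
\]
Equality forces $\varphi$ to have constant sign, and then $\varphi=Q\varphi$ is almost everywhere nonzero. No two such functions are orthogonal, and the image of $Q$ is closed under complex conjugation. So this image is spanned by a single positive unit vector $\varphi$.

Each $\pi_\nu(g)$ commutes with $Q$ and preserves positivity, so it fixes $\varphi$. Then $\varphi^2\nu$ is an invariant probability measure equivalent to $\nu$. This contradicts Lemma~\ref{lem:basic}.\eqref{item:pos}.
\end{proof}

\subsection{The main theorems}

\begin{thm}[Intertwiners]\label{thm:main}
Let a countable group $G$ act acylindrically and nonelementarily on a separable geodesic hyperbolic space $X$. Let $\mu$ be a generating probability measure which has finite entropy or finite first moment in $X$, and let $\nu$ be its harmonic measure on $\bd$. Let $\lambda$ be any quasi-invariant finite Borel measure on $\bd$. If $\nu\ll\lambda$, then every intertwiner $\pi_\nu\to\pi_\lambda$ is a scalar multiple of $\varphi\mapsto(d\nu/d\lambda)^{1/2}\varphi$. Otherwise every intertwiner is zero. In particular, $\pi_\nu$ is irreducible.
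\end{thm}

\begin{proof}
Write $\lambda=\lambda_1+\lambda_2$ with $\lambda_1\ll\check\nu$ and $\lambda_2\perp\check\nu$. Both parts are quasi-invariant, and $\pi_\lambda=\pi_{\lambda_1}\oplus\pi_{\lambda_2}$. By ergodicity, $\lambda_1$ is zero or equivalent to $\check\nu$.

Let $T=T_1\oplus T_2$ be an intertwiner. The component $T_2$ is local by Proposition~\ref{prop:kernel}.\eqref{item:sing}. The component $T_1$ is local by Proposition~\ref{prop:kernel}.\eqref{item:equiv} and Lemma~\ref{lem:nopositive}. So $T$ is local, and Lemma~\ref{lem:local} describes it.

Taking $\lambda=\nu$ shows that the commutant of $\pi_\nu$ consists of scalars, so $\pi_\nu$ is irreducible.
\end{proof}

\begin{thm}[The Bader--Muchnik conjecture]\label{thm:BM}
Let $G$ be a countable acylindrically hyperbolic group and let $\mu$ be a generating probability measure of finite entropy. Then the quasi-regular representation of $G$ on the Poisson boundary of $(G,\mu)$ is irreducible.
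\end{thm}

\begin{proof}
By \cite[Theorem 1.2]{Osi}, $G$ has a possibly infinite generating set whose Cayley graph $X$ is hyperbolic, with the action on $X$ acylindrical and nonelementary. The graph $X$ is separable because $G$ is countable. Theorem~\ref{thm:CFFT} identifies the Poisson boundary with $(\bd,\nu)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{cor}[Rigidity]\label{cor:rigidity}
Let $G,X,\mu,\nu$ be as in Theorem~\ref{thm:main}, and let $\nu'$ be the harmonic measure on $\bd$ of any generating measure. If $\nu$ and $\nu'$ are equivalent, then $\pi_\nu$ and $\pi_{\nu'}$ are unitarily equivalent. Otherwise there is no nonzero intertwiner between them.
\end{cor}

\begin{proof}
Both measures are ergodic, since Lemma~\ref{lem:basic} needs no finiteness assumption. So they are equivalent or mutually singular, and we apply Theorem~\ref{thm:main} with $\lambda=\nu'$.
\end{proof}

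\section{Case study: hierarchically hyperbolic groups}\label{sec:HHG}

Let $(G,\mathfrak S)$ be a hierarchically hyperbolic group, normalized as in \cite{DHS}. Let $\mathcal CS$ be the hyperbolic space associated to the maximal domain, and let $\partial G$ be the compact boundary of \cite{DHS}. There is an equivariant embedding $\partial\mathcal CS\to\partial G$ \cite[Proposition 2.13]{DHS}. The \emph{harmonic measure} on $\partial G$ is the image of the one on $\partial\mathcal CS$, as in \cite[Theorem 9.26]{DHS}.

\begin{cor}[Hierarchically hyperbolic groups]\label{cor:HHG}
Suppose that $\mathcal CS$ is unbounded and $G$ is not virtually cyclic. Let $\mu$ be a generating measure which has finite entropy or finite first moment in $\mathcal CS$, and let $\nu$ be its harmonic measure on $\partial G$. Then $L^2(\partial G,\nu)$ is irreducible.
\end{cor}

\begin{proof}
The action on $\mathcal CS$ is cobounded, and it is acylindrical by \cite[Theorem 14.3]{BHS}. It is nonelementary by \cite[Theorem 1.1]{Osi}. Replace $\mathcal CS$ by an equivariantly quasiisometric Cayley graph of $G$, which is separable and has the same boundary. Now apply Theorem~\ref{thm:main}.
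\end{proof}

\begin{cor}[Mapping class groups]\label{cor:MCG}
Let $S$ be an orientable surface of genus $g$ with $p$ punctures, where $3g-3+p\geq2$. Let $\mu$ be a generating measure on $\MCG(S)$ which has finite entropy or finite first moment in the curve graph, and let $\nu$ be its stationary measure on $\PML(S)$. Then $L^2(\PML(S),\nu)$ is irreducible. If $\mu$ is finitely supported, then this representation is not equivalent to the one defined by the Thurston measure.
\end{cor}

\begin{proof}
The action on the curve graph $\mathcal CS$ is nonelementary, and it is acylindrical by \cite{Bow}. The stationary measure $\nu$ is unique, and it is carried by the set of uniquely ergodic filling laminations \cite{KM}. On this set, forgetting the transverse measure is an equivariant Borel injection into $\partial\mathcal CS$ \cite{Kla}. The image of $\nu$ is stationary, so it is the harmonic measure by Theorem~\ref{thm:MT}. Theorem~\ref{thm:main} now gives irreducibility.

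The Thurston measure class is carried by the same set \cite{Mas}. When $\mu$ is finitely supported, it is singular to $\nu$ \cite{Gad}. So the last assertion also follows from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
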